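\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
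\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Phantom extensions and numerically trivial categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth complex projective curve. We show that the odd part of its noncommutative motive is the motive of an admissible subcategory of the derived category of a smooth projective variety. The Grothendieck group of this subcategory is the Jacobian of $C$. We deduce this from a general result: every isometry between motives of smooth and proper dg categories is induced by a fully faithful functor, once a phantom is glued to the target. It also follows that a smooth and proper dg category is geometric if and only if its motive is.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. A semiorthogonal decomposition of $\Db(X)$ splits the noncommutative motive $U(X)$, and with it the Grothendieck group and the Hochschild homology of $X$. A splitting of the motive, however, need not come from the category. The basic example is a curve $C$ of genus $g\geq 1$. Its motive has a Chow--K\"unneth decomposition
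\[
U(C)\cong\one\oplus\overline U(C)\oplus\one,
\]
in which $\overline U(C)$ accounts for $H^1(C)$, whereas $\Db(C)$ is indecomposable \cite{okawa}.

The problem we consider is whether a summand such as $\overline U(C)$ is nevertheless the motive of an admissible subcategory on some other variety. Such a subcategory would be \emph{numerically trivial}, meaning that its Euler form vanishes identically. Non-zero numerically trivial categories do exist: there are the quasi-phantoms and phantoms of \cite{bbs,go,bbks,krah}, which disproved a conjecture of Kuznetsov \cite[Conjecture~9.1]{kuz-hh}, and the more recent ones of \cite{looming,mxy,liu-shen}. The relations between the vanishing of their various invariants are studied in \cite{go,sosna,matsumoto}. But in all the examples known to us the Hochschild homology is zero, which leaves open whether a numerically trivial category can carry any cohomology at all. Our first result (Corollary~\ref{cor:curves} and Theorem~\ref{thm:threefold}) settles both questions.

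\begin{theorem*}
For every smooth complex projective curve $C$ of genus $g$ there are a smooth projective variety $X$ and an admissible subcategory $\cA\subset\Db(X)$ with $U(\cA)\cong\overline U(C)$. In particular,
\[
K_0(\cA)\cong\Pic^0(C),\qquad \HH_0(\cA)=0,\qquad \dim\HH_{\pm1}(\cA)=g.
\]
If $C$ is general of genus $12$, then $X$ can be taken to be the blow-up of $\PP^3$ along $C$.
\end{theorem*}

The transcendental part of a simply connected surface with unimodular N\'eron--Severi lattice is realized in the same way (Corollary~\ref{cor:surfaces}).

We obtain these categories as orthogonal complements, so the real task is to construct fully faithful functors. The class $\varphi$ of a fully faithful functor satisfies $\varphi^\dagger\varphi=1$, where $\varphi^\dagger$ is the class of the right adjoint. We call any morphism of motives with this property an \emph{isometry}. Our main result (Theorem~\ref{thm:main}) says that, up to phantoms, there is no further constraint.

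\begin{theorem*}
Let $\cB$ and $\cC$ be smooth and proper dg categories and let $\varphi\colon U(\cB)\to U(\cC)$ be an isometry. Then there are a smooth and proper dg category $\cC'=\langle\cP,\cC\rangle$ with $U(\cP)=0$ and a fully faithful functor $\cB\to\cC'$ of class $\varphi$.
\end{theorem*}

The objects of $\cC'$ are triples, consisting of an object of $\cP$, an object of $\cC$ and a morphism linking them. The morphism serves to remove unwanted self-extensions, and the category $\cP$, which is glued from copies of Krah's phantom \cite{krah}, provides it without changing the motive.

We also apply this theorem to Orlov's question \cite{orlov-gluing} whether every smooth and proper dg category is \emph{geometric}, that is, admissible in the derived category of a smooth projective variety. We do not answer that question, but we reduce it to one about Grothendieck groups (Corollary~\ref{cor:geometric}).

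\begin{theorem*}
A smooth and proper dg category is geometric if and only if its motive is a direct summand of the motive of a smooth projective variety.
\end{theorem*}

The closest earlier result is due to Efimov \cite{efimov}. He proved that a smooth and proper dg category embeds in one with a full exceptional collection exactly when the class of its diagonal is decomposable, which amounts to its motive being a summand of some $\one^{\oplus n}$. We owe to that work the idea of using Thomason's theorem on dense subcategories in this setting. What is new here is that the motives are arbitrary, and that the motive of the orthogonal complement is controlled. Another source is the observation that, after gluing one exceptional object to a category, one can sometimes remove a different one. Orlov \cite{orlov-ks} and Alexeev and Kuznetsov \cite{ak} used it to produce new categories with the same motive as a given one. To make the motive smaller we have to remove more exceptional objects than we add.

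Section~\ref{sec:prelim} collects what we need about motives, gluing and phantoms. In Section~\ref{sec:modify} we show how a functor can be modified by means of a phantom, and in Section~\ref{sec:main} we combine these modifications to prove the main theorem. Numerically trivial categories are constructed in Section~\ref{sec:trivial}. Section~\ref{sec:threefold} treats the example in genus $12$, which rests on Brill--Noether theory and uses no phantoms. The application to geometric realizations is in Section~\ref{sec:geometric}.

\section{Smooth and proper categories}\label{sec:prelim}

\subsection{Categories and their motives}

Let $k$ be a field of characteristic zero. By a \emph{category} we mean a small $k$-linear dg category which is smooth, proper, pretriangulated and idempotent complete, and by a \emph{functor} we mean a quasi-functor. We write $\hom$ for the complex of morphisms and $\Hom^*$ for its cohomology. In a semiorthogonal decomposition $\langle\cA,\cB\rangle$ there are no morphisms from $\cB$ to $\cA$.

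We use the following standard facts (see \cite{toen,tv,orlov-gluing}).
\begin{enumerate}
\item The functors from $\cB$ to $\cC$ form a triangulated category $\Fun(\cB,\cC)$, equivalent to that of perfect bimodules. It is classically generated by the functors $\hom(B,-)\otimes C$. Composition is exact in each variable.
\item Every functor $F$ has a left adjoint $F^L$ and a right adjoint $F^R$, and passing to either adjoint is a contravariant exact operation.
\item The image of a fully faithful functor is admissible, and an admissible subcategory is again a category in our sense.
\end{enumerate}

\begin{definition}
The additive category of \emph{motives} is the idempotent completion of the one with an object $U(\cC)$ for each category $\cC$, and with
\[
\Hom(U(\cB),U(\cC))=K_0(\Fun(\cB,\cC)).
\]
We write $U(X)=U(\Db(X))$ and $\one=U(\Db(k))$.
\end{definition}

These are Kontsevich's noncommutative Chow motives, with integer coefficients; see \cite{tabuada}. Every morphism $U(\cB)\to U(\cC)$ is the class $[F]$ of a functor, and $\Hom(\one,U(\cC))=K_0(\cC)$. If $\cC=\langle\cA,\cB\rangle$, the inclusions induce an isomorphism $U(\cA)\oplus U(\cB)\cong U(\cC)$. Hochschild homology is an additive functor of the motive.

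\begin{definition}
For $\varphi=[F]\colon U(\cB)\to U(\cC)$, put $\varphi^\dagger=[F^R]$. We say that $\varphi$ is an \emph{isometry} if $\varphi^\dagger\varphi=1$.
\end{definition}

The class $\varphi^\dagger$ is well defined by (2), and $(\psi\varphi)^\dagger=\varphi^\dagger\psi^\dagger$. An isometry need not be invertible.

Let $\chi$ be the Euler form on $K_0(\cC)$. Its left and right kernels agree by Serre duality, and the quotient of $K_0(\cC)$ by this kernel is the \emph{numerical Grothendieck group} $N(\cC)$. It is free of finite rank, because $\chi$ factors through the finite-dimensional space $\HH_0(\cC)$ \cite{shklyarov}. The kernel consists of the classes killed by all morphisms $U(\cC)\to\one$, so $N(\cC)$ is also an additive functor of the motive. The category $\cC$ is \emph{numerically trivial} if $N(\cC)=0$.

\subsection{Gluing}

Let $\Psi\colon\cP\to\cC$ be a functor. The \emph{gluing} $\Gl(\Psi)$ is the category of triples $(Q,C,u)$, where $Q\in\cP$, $C\in\cC$ and $u\colon\Psi Q\to C$. It is smooth and proper; for this and for what follows see \cite[Section~4]{kl} and \cite[Section~3]{orlov-gluing}. For two triples $T=(Q,C,u)$ and $T'=(Q',C',u')$ there is a long exact sequence
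\begin{equation}\label{eq:les}
\cdots\to\Hom^*(T,T')\to\Hom^*(Q,Q')\oplus\Hom^*(C,C')\xrightarrow{\;\partial\;}\Hom^*(\Psi Q,C')\to\cdots
\end{equation}
with $\partial(s,f)=u'\circ\Psi(s)-f\circ u$.

The projections $q\colon\Gl(\Psi)\to\cP$ and $r\colon\Gl(\Psi)\to\cC$ come with a tautological morphism $\Psi q\to r$. Functors $P\colon\cB\to\cP$ and $F\colon\cB\to\cC$, together with a morphism $u\colon\Psi P\to F$, define a functor
\[
(P,F,u)\colon\cB\longrightarrow\Gl(\Psi).
\]
The embeddings $j(Q)=(Q,0,0)$ and $i(C)=(0,C,0)$ give a decomposition $\Gl(\Psi)=\langle\cP,\cC\rangle$, and
\begin{equation}\label{eq:adjoints}
i^R\cong r,\qquad i^Rj=0,\qquad j^Ri\cong\Psi^R[-1].
\end{equation}
Conversely, every category with a decomposition $\langle\cP,\cC\rangle$ is such a gluing.

\begin{theorem}[{Orlov \cite[Theorem~4.15]{orlov-gluing}}]\label{thm:orlov}
A gluing of two geometric categories is geometric.
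\end{theorem}

\begin{lemma}\label{lem:add}
Suppose that $\chi$ is unimodular on $N(\cC)$, and let $\beta\colon N(\cC)\to\Z$ be a homomorphism. Then there is a category $\langle E,\cC\rangle$, with $E$ exceptional, such that $\chi(E,y)=\beta(y)$ for all $y\in K_0(\cC)$.
\end{lemma}

\begin{proof}
Choose $C\in\cC$ with $\chi(C,-)=-\beta$, glue along the functor $\Db(k)\to\cC$ which sends $k$ to $C$, and take $E=j(k)$.
\end{proof}

\subsection{Phantom extensions}

Let $S$ be the blow-up of $\PP^2_\C$ at ten general points. It has a full exceptional collection of length $13$. Krah \cite[Theorem~1.1]{krah} found on $S$ an exceptional collection of $13$ line bundles which is not full. His proof uses the generality of the points only through the vanishing of $H^0$ for finitely many line bundles. This is a Zariski open condition, so the points can be given rational coordinates and the example is defined over $k$.

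Let $\cP_0\neq0$ be the right orthogonal of Krah's collection. The collection is a basis of $K_0(S)$, since its Gram matrix is unimodular. It therefore induces an isomorphism from $\one^{\oplus13}$ to $U(S)\cong\one^{\oplus13}$, and so $U(\cP_0)=0$.

\begin{definition}
An \emph{elementary phantom} is a category with a semiorthogonal decomposition into finitely many copies of $\cP_0$. A \emph{phantom extension} of $\cC$ is a category $\cC'=\langle\cP,\cC\rangle$, where $\cP$ is an elementary phantom.
\end{definition}

A phantom extension of a phantom extension of $\cC$ is a phantom extension of $\cC$. If $i\colon\cC\to\cC'$ is the inclusion in a phantom extension, then $[i]$ is an isomorphism of motives, with inverse $[i^R]$. We use it to identify $U(\cC')$ with $U(\cC)$.

\section{Modification of functors by phantoms}\label{sec:modify}

Here we turn equalities in $K_0$ into isomorphisms of functors. The error in such an equality is a functor of class zero. We first factor it through a phantom, and then cancel it by gluing that phantom to the target.

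\subsection{Functors of class zero}

A strictly full triangulated subcategory $\cS$ of an essentially small triangulated category $\mathcal T$ is \emph{dense} if every object of $\mathcal T$ is a direct summand of an object of $\cS$. By a theorem of Thomason \cite[Theorem~2.1]{thomason}, an object of $\mathcal T$ then belongs to $\cS$ if and only if its class lies in the image of $K_0(\cS)\to K_0(\mathcal T)$.

\begin{proposition}\label{prop:factor}
Let $T\colon\cB\to\cC$ be a functor with $[T]=0$. Then there are an elementary phantom $\cP$ and functors $P\colon\cB\to\cP$ and $\Phi\colon\cP\to\cC$ such that $T\cong\Phi P$.
\end{proposition}

\begin{proof}
Let $\cS\subset\Fun(\cB,\cC)$ consist of the functors which have such a factorization. By Thomason's theorem it is enough to show that $\cS$ is triangulated and dense.

It is clearly closed under shifts. Let $f\colon\Phi_1P_1\to\Phi_2P_2$ be a morphism between functors which factor through $\cP_1$ and $\cP_2$, and put
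\[
\cP=\Gl(\Phi_2^R\Phi_1)=\langle\cP_1,\cP_2\rangle.
\]
This is an elementary phantom. The morphism $f$ is adjoint to a morphism $u\colon\Phi_2^R\Phi_1P_1\to P_2$, so we have a functor $P=(P_1,P_2,u)\colon\cB\to\cP$. The tautological morphism $\Phi_2^R\Phi_1q\to r$ is adjoint to a morphism $\Phi_1q\to\Phi_2r$, whose cone we call $\Phi$. Then $\Phi P$ is a cone of $f$. Hence $\cS$ is triangulated.

The direct summands of objects of $\cS$ form a thick subcategory, so for density it suffices to consider the generators $\hom(B,-)\otimes C$. Choose $0\neq Q\in\cP_0$ and put
\[
P=\hom(B,-)\otimes Q,\qquad\Phi=\hom(Q,-)\otimes C.
\]
Then $\Phi P\cong\hom(B,-)\otimes\hom(Q,Q)\otimes C$. This has $\hom(B,-)\otimes C$ as a direct summand, because $k$ is a direct summand of the complex $\hom(Q,Q)$.
\end{proof}

\subsection{Retractions}

\begin{proposition}\label{prop:retract}
Let $F\colon\cB\to\cC$ and $\omega\colon\cC\to\cB$ satisfy $[\omega F]=1$. Then there are a phantom extension $i\colon\cC\to\cC_1$ and functors $F_1\colon\cB\to\cC_1$ and $\omega_1\colon\cC_1\to\cB$ such that
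\[
i^RF_1\cong F,\qquad\omega_1i\cong\omega,\qquad\omega_1F_1\cong\Id_\cB.
\]
\end{proposition}

\begin{proof}
The functor $\Id_\cB[-1]\oplus\omega F$ has class zero. By Proposition~\ref{prop:factor} it is isomorphic to $\Phi P$, with $P\colon\cB\to\cP$ and $\Phi\colon\cP\to\cB$. The projection $\Phi P\to\omega F$ has cone $\Id_\cB$, and it is adjoint to a morphism $u\colon\omega^L\Phi P\to F$.

Put $\cC_1=\Gl(\omega^L\Phi)$ and $F_1=(P,F,u)$. Let $\omega_1$ be the cone of the morphism $\Phi q\to\omega r$ adjoint to the tautological one. Then $\omega_1F_1$ is the cone of the projection above. The other two isomorphisms hold because $i^R\cong r$, $qi=0$ and $ri\cong\Id_\cC$.
\end{proof}

\subsection{Fully faithful functors}

The next proposition is the central step.

\begin{proposition}\label{prop:rigid}
Let $F,G\colon\cB\to\cC$ satisfy $[F]=[G]$ and $G^RF\cong\Id_\cB$. Then there are a phantom extension $i\colon\cC\to\cC_2$ and a fully faithful functor $F_2\colon\cB\to\cC_2$ with $i^RF_2\cong F$.
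\end{proposition}

\begin{proof}
Let $\varepsilon\colon G\to F$ be adjoint to an isomorphism $\Id_\cB\to G^RF$. Thus, for all $B,B'\in\cB$, we have an isomorphism
\begin{equation}\label{eq:epsilon}
\Hom^*(B,B')\xrightarrow{\;\cong\;}\Hom^*(GB,FB'),\qquad b\mapsto\varepsilon_{B'}\circ G(b)=F(b)\circ\varepsilon_B.
\end{equation}
The cone of $\varepsilon$ has class zero. By Proposition~\ref{prop:factor} there is a distinguished triangle
\[
G\xrightarrow{\;\varepsilon\;}F\longrightarrow\Phi P\xrightarrow{\;\delta\;}G[1],
\]
where $P\colon\cB\to\cP$, $\Phi\colon\cP\to\cC$ and $\cP$ is an elementary phantom.

Let $\eta\colon\Id_\cP\to PP^L$ and $c\colon P^LP\to\Id_\cB$ be the unit and the counit. Put $\theta=(\delta P^L)\circ(\Phi\eta)$, and define $\Psi\colon\cP\to\cC$ by a distinguished triangle
\[
GP^L\xrightarrow{\;\alpha\;}\Psi\longrightarrow\Phi\xrightarrow{\;\theta\;}GP^L[1].
\]
We have $(Gc)[1]\circ(\theta P)=\delta\circ(\Phi Pc)\circ(\Phi\eta P)=\delta$. Hence there is a morphism of triangles
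\begin{equation}\label{eq:triangles}
\begin{CD}
GP^LP @>{\alpha P}>> \Psi P @>>> \Phi P @>{\theta P}>> GP^LP[1]\\
@V{Gc}VV @V{u}VV @| @VVV\\
G @>{\varepsilon}>> F @>>> \Phi P @>{\delta}>> G[1].
\end{CD}
\end{equation}
Put $\cC_2=\Gl(\Psi)$ and $F_2=(P,F,u)$. It remains to show that $F_2$ is fully faithful.

Fix $B,B'\in\cB$ and write $I=\Hom^*(\Phi PB,FB')$. Evaluate \eqref{eq:triangles} at $B$ and apply $\Hom^*(-,FB')$. The lower row gives a long exact sequence
\[
\cdots\to I\to\Hom^*(FB,FB')\to\Hom^*(GB,FB')\to\cdots.
\]
By \eqref{eq:epsilon} the last term is $\Hom^*(B,B')$, and $b\mapsto F(b)$ is a section of the last map. Therefore
\begin{equation}\label{eq:split1}
\Hom^*(B,B')\oplus I\xrightarrow{\;\cong\;}\Hom^*(FB,FB').
\end{equation}
The upper row gives a long exact sequence
\[
\cdots\to I\to\Hom^*(\Psi PB,FB')\to\Hom^*(GP^LPB,FB')\to\cdots.
\]
By \eqref{eq:epsilon} the last term is $\Hom^*(P^LPB,B')\cong\Hom^*(PB,PB')$. For $s\in\Hom^*(PB,PB')$ we compute
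\[
u_{B'}\circ\Psi(s)\circ\alpha_{PB}=u_{B'}\circ\alpha_{PB'}\circ GP^L(s)=\varepsilon_{B'}\circ G\bigl(c_{B'}\circ P^L(s)\bigr).
\]
Since $c_{B'}\circ P^L(s)$ is the adjoint of $s$, the map $s\mapsto u_{B'}\circ\Psi(s)$ is a section of the last map in this sequence. Therefore
\begin{equation}\label{eq:split2}
\Hom^*(PB,PB')\oplus I\xrightarrow{\;\cong\;}\Hom^*(\Psi PB,FB').
\end{equation}
By the middle square of \eqref{eq:triangles}, composition with $u_B$ takes the summand $I$ of \eqref{eq:split1} identically to the summand $I$ of \eqref{eq:split2}.

Now consider \eqref{eq:les} for $F_2B$ and $F_2B'$. By \eqref{eq:split1}, the source of $\partial$ is
\[
\Hom^*(PB,PB')\oplus\Hom^*(B,B')\oplus I.
\]
By \eqref{eq:split2}, the restriction of $\partial$ to the first and third summands is an isomorphism. So $\partial$ is surjective, and its kernel $\Hom^*(F_2B,F_2B')$ projects isomorphically onto $\Hom^*(B,B')$. This projection sends $F_2(b)$ to $b$, which proves that $F_2$ is fully faithful.
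\end{proof}

\section{Realization of isometries}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
A morphism $\varphi\colon U(\cB)\to U(\cC)$ is an isometry if and only if it is the class of a fully faithful functor from $\cB$ to a phantom extension of $\cC$.
\end{theorem}

\begin{proof}
Let $i\colon\cC\to\cC'$ be a phantom extension and let $F'$ be fully faithful with $[F']=[i]\varphi$. Then $1=[F']^\dagger[F']=\varphi^\dagger[i^Ri]\varphi=\varphi^\dagger\varphi$.

Conversely, let $\varphi=[F]$ be an isometry. Apply Proposition~\ref{prop:retract} with $\omega=F^R$, and put $G_1=\omega_1^L$, so that $G_1^RF_1\cong\Id_\cB$. Since $[ii^R]=1$, we have
\[
[F_1]=[ii^RF_1]=[iF],\qquad[\omega_1]=[\omega_1ii^R]=[F^Ri^R].
\]
Passing to left adjoints in the second equality gives $[G_1]=[iF]=[F_1]$. Thus Proposition~\ref{prop:rigid} applies to $F_1$ and $G_1$. It yields a fully faithful functor of class $\varphi$ into a phantom extension of $\cC_1$, hence of $\cC$.
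\end{proof}

\begin{corollary}
If there is an invertible isometry $U(\cB)\to U(\cC)$, then $\cB$ and $\cC$ are admissible subcategories of one and the same category, in which both have orthogonal complements with zero motive.
\end{corollary}

\begin{proof}
In Theorem~\ref{thm:main}, the motive of the complement of $\cB$ is the cokernel of $\varphi$.
\end{proof}

A sequence $e_1,\dots,e_n$ in $K_0(\cC)$ is \emph{numerically exceptional} if $\chi(e_a,e_a)=1$ for all $a$ and $\chi(e_a,e_b)=0$ for $a>b$.

\begin{corollary}\label{cor:exceptional}
Every numerically exceptional sequence in $K_0(\cC)$ is the sequence of classes of an exceptional collection in a phantom extension of $\cC$.
\end{corollary}

\begin{proof}
Repeated use of Lemma~\ref{lem:add} gives a category $\cB$ with a full exceptional collection $B_1,\dots,B_n$ such that $\chi(B_a,B_b)=\chi(e_a,e_b)$. Since $U(\cB)\cong\one^{\oplus n}$, a morphism of motives out of $U(\cB)$ is the same thing as a homomorphism out of $K_0(\cB)$. Define $\varphi$ by $[B_a]\mapsto e_a$. For $x,y\in K_0(\cB)$ we have
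\[
\chi(x,\varphi^\dagger\varphi y)=\chi(\varphi x,\varphi y)=\chi(x,y).
\]
As $\chi$ is non-degenerate on $K_0(\cB)$, it follows that $\varphi$ is an isometry, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Numerically trivial categories}\label{sec:trivial}

\subsection{Removing the numerical classes}

Let $e_1,\dots,e_n\in K_0(\cC)$ map to a basis of $N(\cC)$, and put
\[
\det(\cC)=\det\bigl(\chi(e_a,e_b)\bigr).
\]
This integer is independent of the basis and is multiplicative in semiorthogonal decompositions.

Suppose that $\det(\cC)=\pm1$. The classes $e_a$ define a morphism $e\colon\one^{\oplus n}\to U(\cC)$, and $e^\dagger e$ is their Gram matrix. So $e$ is split injective, with cokernel isomorphic to $\ker e^\dagger$. For any other choice $e'$, the matrix $e^\dagger e'$ is also invertible, so $e'$ has the same cokernel up to isomorphism.

\begin{definition}
If $\det(\cC)=\pm1$, the \emph{reduced motive} $\overline U(\cC)$ is the cokernel of $e$.
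\end{definition}

Thus $U(\cC)\cong\one^{\oplus n}\oplus\overline U(\cC)$, and $\Hom(\one,\overline U(\cC))$ is the kernel of $K_0(\cC)\to N(\cC)$. The reduced motive is additive in semiorthogonal decompositions. It vanishes for $\Db(k)$ and for elementary phantoms, and it equals $U(\cC)$ if $\cC$ is numerically trivial.

\begin{lemma}\label{lem:lattice}
If $\det(\cC)=1$, there is a category $\langle E_m,\dots,E_1,\cC\rangle$, with the $E_l$ exceptional, whose numerical Grothendieck group has a numerically exceptional basis.
\end{lemma}

\begin{proof}
Consider a category $\cC_l=\langle E_l,\dots,E_1,\cC\rangle$ and a basis $f_1,\dots,f_n,v_l,\dots,v_1$ of $N(\cC_l)$ with the following property: $\chi(v_h,v_h)=1$, and $\chi(v_h,y)=0$ for every basis element $y$ which precedes $v_h$. We start from $l=0$ and any basis of $N(\cC)$.

Let $a\neq b$ and $t\in\Z$. We claim that we can pass from $l$ to $l+1$ in such a way that, in the Gram matrix of $f_1,\dots,f_n$, $t$ times row $a$ is subtracted from row $b$. Put $x=tf_a$. By Lemma~\ref{lem:add} we can add an exceptional object $E_{l+1}$ whose class $\epsilon$ satisfies
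\[
\chi(\epsilon,f_c)=-\chi(x,f_c)-\delta_{bc}\qquad(1\leq c\leq n).
\]
In particular $\chi(\epsilon,x)=-\chi(x,x)$. Also $\chi(y,\epsilon)=0$ for all $y\in N(\cC_l)$. Put
\[
v_{l+1}=\epsilon+x,\qquad f'_c=f_c+\delta_{bc}\,\epsilon.
\]
Then $f'_1,\dots,f'_n,v_{l+1},\dots,v_1$ is a basis of $N(\cC_{l+1})$, and
\[
\chi(v_{l+1},v_{l+1})=1,\qquad\chi(v_{l+1},f'_c)=0,\qquad\chi(f'_c,f'_d)=\chi(f_c,f_d)-\delta_{bc}\,\chi(x,f_d).
\]
For $h\leq l$ we still have $\chi(v_h,f'_c)=\chi(v_h,v_{l+1})=0$. This proves the claim.

Since $\mathrm{SL}(n,\Z)$ is generated by elementary matrices, finitely many such steps turn the Gram matrix of the $f_c$ into the identity.
\end{proof}

\begin{remark}
The step in this proof is a numerical counterpart of the construction in \cite{orlov-ks}. It is also analogous to the stabilization of Seifert forms by plumbing Hopf bands (cf.\ \cite{mm}).
\end{remark}

\begin{theorem}\label{thm:trivial}
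For a category $\cC$ the following are equivalent.
\begin{enumerate}
\item $\det(\cC)=1$.
\item There is a category with two semiorthogonal decompositions
\[
\langle\cP,E_m,\dots,E_1,\cC\rangle=\langle\cA,E'_1,\dots,E'_s\rangle,
\]
where $\cP$ is an elementary phantom, the $E_l$ and $E'_l$ are exceptional, and $\cA$ is numerically trivial.
\end{enumerate}
In this case $U(\cA)\cong\overline U(\cC)$, and $\cA$ is geometric if $\cC$ is.
\end{theorem}

\begin{proof}
Assume (1). Lift the basis of Lemma~\ref{lem:lattice} to $K_0$ and apply Corollary~\ref{cor:exceptional}. The right orthogonal $\cA$ of the resulting collection has $N(\cA)=0$, by additivity of $N$. This gives (2).

Assume (2). Computing the determinant and the reduced motive from each decomposition gives $\det(\cC)=1$ and $\overline U(\cC)\cong U(\cA)$. The last assertion follows from Theorem~\ref{thm:orlov}.
\end{proof}

\subsection{Curves and surfaces}

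\begin{corollary}\label{cor:curves}
Let $C$ be a smooth connected projective curve of genus $g$ over $k$, with a rational point $p$. There is a geometric category $\cA$ with $U(\cA)\cong\overline U(C)$. It has $K_0(\cA)\cong\Pic^0(C)$ and $\dim\HH_{\pm1}(\cA)=g$, and $\HH_i(\cA)=0$ for $i\neq\pm1$.
\end{corollary}

\begin{proof}
We have $K_0(C)=\Z[\cO_C]\oplus\Z[\cO_p]\oplus\Pic^0(C)$, and the last summand is numerically trivial. The Gram matrix of $\cO_C$ and $\cO_p$ is
\[
\begin{pmatrix}1-g&1\\-1&0\end{pmatrix},
\]
so Theorem~\ref{thm:trivial} applies. The Hochschild homology of $C$ has dimensions $g,2,g$ in degrees $-1,0,1$, and $\one^{\oplus2}$ accounts for degree $0$.
\end{proof}

\begin{remark}
Over $\C$, a geometric category with $K_0=0$ has no Hochschild homology \cite[Theorem~5.5]{go}. Corollary~\ref{cor:curves} shows that this fails over $\mathbb Q$: take for $C$ an elliptic curve with trivial Mordell--Weil group.
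\end{remark}

\begin{corollary}\label{cor:surfaces}
Let $Y$ be a simply connected smooth complex projective surface whose N\'eron--Severi lattice is unimodular of rank $\rho$. There is a numerically trivial geometric category $\cA$ with $U(Y)\cong\one^{\oplus(\rho+2)}\oplus U(\cA)$. Its Grothendieck group is the Chow group of zero-cycles of degree zero on $Y$, and
\[
\dim\HH_{\pm2}(\cA)=h^{2,0}(Y),\qquad\dim\HH_0(\cA)=h^{1,1}(Y)-\rho.
\]
\end{corollary}

\begin{proof}
The filtration of $K_0(Y)$ by codimension has quotients $\Z$, $\Pic(Y)$ and $\mathrm{CH}_0(Y)$. Let $D_1,\dots,D_\rho$ be a basis of $\Pic(Y)$ and put $d_a=[\cO_Y]-[\cO_Y(-D_a)]$. Then $[\cO_p],d_1,\dots,d_\rho,[\cO_Y]$ is a basis of the numerical Grothendieck group, and the numerically trivial classes are the zero-cycles of degree zero.

The class $[\cO_p]$ pairs to $1$ with $[\cO_Y]$ and to $0$ with the other basis elements, on either side. Moreover $\chi(d_a,d_b)=-D_a\cdot D_b$. So the determinant is $-\det(-D_a\cdot D_b)$, which equals $1$ by the Hodge index theorem. Now apply Theorem~\ref{thm:trivial}.
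\end{proof}

This covers, for instance, a K3 surface whose Picard lattice is the hyperbolic plane.

\section{A rational threefold}\label{sec:threefold}

The preceding construction gives no control on the dimension of the ambient variety. For curves of genus $12$ we can do without phantoms and work on a threefold. In this section $k=\C$, and $K$ denotes the canonical bundle of the curve.

\subsection{Linear series on a general curve of genus $12$}

On a general curve $C$ of genus $12$ there are finitely many linear series $g^1_7$, $g^2_{10}$ and $g^3_{12}$, and at least one of each kind, since the Brill--Noether number $\rho(g,r,d)$ is zero in all three cases. They are complete and free of base points. The corresponding line bundles have $(h^0,h^1)$ equal to $(2,6)$, $(3,4)$ and $(4,3)$.

\begin{lemma}\label{lem:secant}
If $L$ and $M$ are two of these line bundles and $\deg L<\deg M$, then $H^0(C,ML^{-1})=0$.
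\end{lemma}

\begin{proof}
Let $0\leq f<e$ and $r-e+f\geq0$. By Farkas \cite[Theorem~0.1]{farkas}, if
\[
\rho(g,r,d)-f(r+1-e+f)+e<0,
\]
then on a general curve no effective divisor of degree $e$ imposes at most $e-f$ conditions on a $g^r_d$. A non-zero section of $ML^{-1}$ would give such a divisor for $|M|$, with $(r,e,f)$ equal to $(2,3,2)$, $(3,5,3)$ or $(3,2,1)$. In each case the left hand side is $-1$.
\end{proof}

The proof of the next proposition follows the method used by Eisenbud and Harris for the Petri map \cite{eh-petri}.

\begin{proposition}\label{prop:nets}
A general curve $C$ of genus $12$ has line bundles $B$ and $B'$, each giving a $g^2_{10}$, such that $H^0(C,B)\otimes H^0(C,B')\to H^0(C,BB')$ is injective.
\end{proposition}

\begin{proof}
Let $X_0$ be a chain of elliptic curves $Z_1,\dots,Z_{12}$, with points $x_{m-1},x_m\in Z_m$ whose difference is not torsion, the nodes being $x_1,\dots,x_{11}$.

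We first recall the refined limit series $g^2_{10}$ on $X_0$. Let $i_1,\dots,i_{12}$ be a word containing each of the letters $0,1,2$ four times. Put $a^0=(0,1,2)$, and obtain $a^m=(a^m_0,a^m_1,a^m_2)$ from $a^{m-1}$ by adding $1$ to the two entries of index different from $i_m$. Assume that every $a^m$ is strictly increasing. Then the line bundle
\[
\cO_{Z_m}\bigl(a^m_{i_m}x_{m-1}+(10-a^m_{i_m})x_m\bigr)
\]
has sections $s_0,s_1,s_2$, unique up to scalars, with
\begin{equation}\label{eq:orders}
\ord_{x_{m-1}}s_i=a^{m-1}_i,\qquad\ord_{x_m}s_i=10-a^m_i,
\end{equation}
and they span the aspect on $Z_m$ of a refined limit series. There are no others. Indeed, for any refined series at most one vanishing order can fail to increase across $Z_m$, because $x_m-x_{m-1}$ is not torsion. The sum of the three orders starts at $3$ or more and ends at $27$ or less, so it increases by exactly $2$ at each step.

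Choose a one-parameter smoothing of $X_0$ whose generic fibre satisfies the Gieseker--Petri theorem. The limit series above are isolated and $\rho(12,2,10)=0$. Hence, by the smoothing theorem \cite[Theorem~3.4]{eh-limit}, after a finite base change each of them is the limit of a $g^2_{10}$ on the generic fibre. We take the two series $V$ and $V'$ given by the words
\[
(i_m)=0000\,1111\,2222,\qquad(j_m)=012\,012\,012\,012,
\]
with vanishing sequences $a^m$ and $b^m$. Consider the sets
\[
\Delta_m=\{a^m_i-a^m_{i_m}\mid i\neq i_m\},\qquad\Delta'_m=\{b^m_j-b^m_{j_m}\mid j\neq j_m\}.
\]
Their values are as follows:
\[
\begin{array}{c|cccccc}
m&1&2&3&4&5&6\\\hline
\Delta_m&2,3&3,4&4,5&5,6&-4,2&-3,3\\
\Delta'_m&2,3&-1,2&-2,-1&2,3&-1,2&-2,-1
\end{array}
\]
\[
\begin{array}{c|cccccc}
m&7&8&9&10&11&12\\\hline
\Delta_m&-2,4&-1,5&-5,-4&-4,-3&-3,-2&-2,-1\\
\Delta'_m&2,3&-1,2&-2,-1&2,3&-1,2&-2,-1
\end{array}
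\]
Thus $\Delta_m$ meets $\Delta'_m$ only for $m\in\{1,5,8,12\}$.

Resolve the singularities of the total space. This inserts chains of rational curves at the nodes and leaves the aspects on the $Z_m$ unchanged. Let $t$ be a uniformizer of the base. Each component $Z$ of the new chain determines, up to scaling, lattices $V_Z\subset V$ and $V'_Z\subset V'$ whose reductions are the aspects on $Z$.

Suppose that $0\neq\xi\in V\otimes V'$ lies in the kernel of multiplication. Scale $\xi$ to a primitive element of $V_Z\otimes V'_Z$ and let $\xi_Z$ be its reduction. This is a non-zero tensor in the kernel of multiplication on $Z$. Its \emph{order} at a point of $Z$ is its position in the tensor product of the two filtrations by order of vanishing. If $\xi_Z=\sum c_{ij}s_i\otimes s'_j$, the order is at least the minimum of $\ord s_i+\ord s'_j$ over the pairs with $c_{ij}\neq0$. Equality holds when each of the two bases has distinct orders at the point. In that case the minimum is attained at least twice, since $\sum c_{ij}s_is'_j=0$. In particular the order is at least $1$.

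Let $o(Z)$ and $o'(Z)$ be the orders of $\xi_Z$ at the first and second marked points of $Z$. We need two inequalities.

First, if the component $W$ follows $Z$, then
\begin{equation}\label{eq:node}
o(W)\geq20-o'(Z).
\end{equation}
The lattices can be scaled to have the following property \cite[Section~1]{eh-petri}: if $\sigma$ is primitive in $V_Z$ and $t^n\sigma$ is primitive in $V_W$, then at the node $\sigma|_Z$ vanishes to order at least $10-n$ and $(t^n\sigma)|_W$ to order at least $n$. Choose bases $\sigma_i$ of $V_Z$ and $\sigma'_j$ of $V'_Z$ such that the $t^{n_i}\sigma_i$ and $t^{n'_j}\sigma'_j$ are bases of $V_W$ and $V'_W$. Write $\xi=\sum\gamma_{ij}\sigma_i\otimes\sigma'_j$, scaled to be primitive, and put
\[
\nu=\max_{i,j}\,(n_i+n'_j-\ord_t\gamma_{ij}).
\]
Then $t^\nu\xi$ is primitive in $V_W\otimes V'_W$. The terms which survive in $\xi_Z$ have $n_i+n'_j\leq\nu$, and those which survive in $\xi_W$ have $n_i+n'_j\geq\nu$. Hence $o'(Z)\geq20-\nu$ and $o(W)\geq\nu$, which proves \eqref{eq:node}.

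Secondly,
\begin{equation}\label{eq:component}
20-o'(Z)\geq o(Z)+
\begin{cases}
0&\text{if $Z$ is rational,}\\
1&\text{if $Z=Z_m$ with $m\in\{1,5,8,12\}$,}\\
2&\text{otherwise.}
\end{cases}
\end{equation}
For rational $Z$, use bases with distinct orders at both points, and the fact that each section has only $10$ zeros. For $Z=Z_m$, use the bases \eqref{eq:orders}. The two orders of $s_i$ add up to $10$ if $i=i_m$ and to $9$ otherwise, and likewise for $s'_j$. Suppose that $o(Z)+o'(Z)\geq19$. Then every term of $\xi_Z$ has $i=i_m$ or $j=j_m$. Two terms of minimal order at $x_m$ must differ in both indices, so they are $(i,j_m)$ and $(i_m,j)$ with $i\neq i_m$ and $j\neq j_m$. It follows that $o(Z)+o'(Z)=19$ and that $a^m_i+b^m_{j_m}=a^m_{i_m}+b^m_j$. So $\Delta_m$ meets $\Delta'_m$, and \eqref{eq:component} is proved.

Combining \eqref{eq:node} and \eqref{eq:component} along the chain, we get
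\[
20-o'(Z_{12})\geq o(Z_1)+4\cdot1+8\cdot2\geq21,
\]
which is impossible. Hence multiplication is injective on $V\otimes V'$. Over the locus of curves satisfying the Gieseker--Petri theorem, the triples $(C,B,B')$ form a finite \'etale cover, on which injectivity is an open condition. The result follows.
\end{proof}

\subsection{An exceptional collection of maximal length}

\begin{theorem}\label{thm:threefold}
Let $C$ be a general curve of genus $12$, embedded in any way in $\PP^3$, and let $X$ be the blow-up of $\PP^3$ along $C$. Then $\Db(X)$ has a semiorthogonal decomposition consisting of six exceptional objects and a numerically trivial category $\cA$ with $U(\cA)\cong\overline U(C)$.
\end{theorem}

\begin{proof}
Let $H$ be the pullback of a plane. Let $\Phi\colon\Db(C)\to\Db(X)$ be pullback to the exceptional divisor followed by pushforward. By \cite{orlov-blowup}, $\Phi$ is fully faithful and
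\[
\Db(X)=\langle\cO_X(-3H),\cO_X(-2H),\cO_X(-H),\cC\rangle,\qquad\cC=\langle\cO_X,\Phi(\Db(C))\rangle.
\]
Since $N(\cC)$ has rank $3$ and $\overline U(\cC)\cong\overline U(C)$, it is enough to find an exceptional collection of length $3$ in $\cC$.

We have $\Hom^*(\cO_X,\Phi L)=H^*(C,L)$. For a line bundle $L$ on $C$, let $E_L$ be the cone of the evaluation map $H^0(C,L)\otimes\cO_X\to\Phi L$. For a second line bundle $M$,
\[
\Hom^*(\cO_X,E_M)=H^1(C,M)[-1],\qquad\Hom^*(\Phi L,E_M)=H^*(C,ML^{-1}).
\]
Hence $\Hom^0(E_L,E_M)=H^0(C,ML^{-1})$, and the remaining groups are the kernel and the cokernel of the cup product
\[
H^1(C,ML^{-1})\longrightarrow H^0(C,L)^*\otimes H^1(C,M).
\]
This map is Serre dual to the multiplication
\[
\mu_{L,M}\colon H^0(C,L)\otimes H^0(C,KM^{-1})\longrightarrow H^0(C,KLM^{-1}).
\]

Let $L_1$ be a $g^1_7$, and put $L_2=B$ and $L_3=KB'^{-1}$, with $B$ and $B'$ as in Proposition~\ref{prop:nets}. Each Petri map $\mu_{L_a,L_a}$ is bijective \cite{gieseker}, so the objects $E_{L_a}$ are exceptional. These are the exceptional objects found by Alexeev and Kuznetsov \cite{ak}.

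Let $a<b$. By Lemma~\ref{lem:secant}, $H^0(C,L_bL_a^{-1})=0$. By Riemann--Roch, the source and the target of $\mu_{L_a,L_b}$ then have the same dimension, namely $8$, $6$ and $9$ for $(a,b)=(1,2)$, $(1,3)$ and $(2,3)$. For $a=1$, the base point free pencil trick identifies the kernel with $H^0(C,KL_b^{-1}L_1^{-1})$. This vanishes by Lemma~\ref{lem:secant}, because $KL_b^{-1}$ gives a $g^3_{12}$ or a $g^2_{10}$. For $(a,b)=(2,3)$, the map is injective by Proposition~\ref{prop:nets}. Thus $\Hom^*(E_{L_a},E_{L_b})=0$, and $E_{L_3},E_{L_2},E_{L_1}$ is an exceptional collection.
\end{proof}

\begin{remark}
The even cohomology of $X$ has dimension $6$, so this collection is as long as possible, and yet $b_3(X)=24$.
\end{remark}

\section{An application to geometric realizations}\label{sec:geometric}

We return to an arbitrary field $k$ of characteristic zero. At the cost of a second copy of the target, every split injection of motives can be made into an isometry.

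\begin{proposition}\label{prop:double}
If $U(\cB)$ is a direct summand of $U(\cC)$, then $\cB$ is an admissible subcategory of a category of the form $\langle\cP,\cC,\cC\rangle$, where $\cP$ is an elementary phantom.
\end{proposition}

\begin{proof}
Let $\varphi=[F]\colon U(\cB)\to U(\cC)$ and $\psi=[\omega]\colon U(\cC)\to U(\cB)$ satisfy $\psi\varphi=1$. Put
\[
\Psi=\Id_\cC\oplus\Id_\cC\oplus\omega^L\omega[1],
\]
so that $[\Psi^R]=2-\psi^\dagger\psi$. Let $F'=jF\oplus iF\colon\cB\to\Gl(\Psi)$. By \eqref{eq:adjoints},
\[
[F']^\dagger[F']=\varphi^\dagger\bigl(2-[\Psi^R]\bigr)\varphi=(\psi\varphi)^\dagger(\psi\varphi)=1.
\]
Now apply Theorem~\ref{thm:main} to $[F']$.
\end{proof}

\begin{definition}
A class $\fK$ of categories is \emph{closed} if it contains $\Db(k)$ and is stable under equivalence, under gluing and under passing to admissible subcategories.
\end{definition}

\begin{theorem}\label{thm:closed}
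Let $\fK$ be a closed class. A category $\cB$ belongs to $\fK$ if and only if $U(\cB)$ is a direct summand of the motive of a member of $\fK$.
\end{theorem}

\begin{proof}
The class $\fK$ contains every category with a full exceptional collection. Hence it contains $\cP_0$, and so every elementary phantom. The statement follows from Proposition~\ref{prop:double}.
\end{proof}

By Theorem~\ref{thm:orlov}, the geometric categories form a closed class. We obtain the following criterion.

\begin{corollary}\label{cor:geometric}
A category $\cB$ is geometric if and only if there are a smooth projective variety $Y$ and functors $\cB\to\Db(Y)\to\cB$ whose composition has the class of the identity in $K_0(\Fun(\cB,\cB))$.
\end{corollary}

Theorem~\ref{thm:closed} also keeps track of dimensions. Let $\fK_n$ be the smallest closed class containing the derived categories of all smooth projective varieties of dimension at most $n$.

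\begin{corollary}\label{cor:dimension}
A category $\cB$ belongs to $\fK_n$ if and only if $U(\cB)$ is a direct summand of a finite sum of motives of smooth projective varieties of dimension at most $n$.
\end{corollary}

\begin{proof}
The categories with the latter property form a closed class, which therefore contains $\fK_n$. The converse follows from Theorem~\ref{thm:closed}.
\end{proof}

For $n=0$ and $k$ algebraically closed, this recovers the theorem of Efimov quoted in the introduction.

\end{document}
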